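\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
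\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\idist}[1]{\langle #1\rangle}

\begin{document}
\title{Isolation theorems for split groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isolation theorem of Cassels and Swinnerton-Dyer, in the form given to it by Lindenstrauss and Weiss, concerns the full diagonal subgroup of $\SL_d(\R)$. We prove an isolation theorem for arbitrary split subgroups of dimension at least two, acting on arithmetic quotients of arbitrary semisimple groups. In simply laced groups, an orbit accumulating on a generic compact torus orbit is dense or lies in such a torus orbit. In $\SO(n+1,n)$ its closure need not even be homogeneous. As an application, for $\theta=\sqrt[5]{2}$ and all $\beta_1,\dots,\beta_4\in\R$,
$$\liminf_{q\to\infty}\ q\,\idist{q\theta-\beta_1}\max_{2\le i\le4}\idist{q\theta^i-\beta_i}^3=0,$$
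where $\idist{\cdot}$ is the distance to the nearest integer.
\end{abstract}
\maketitle

\section{Introduction and results}
Let $\bG<\SL_N$ be a connected semisimple group defined over $\Q$, let $G=\bG(\R)^\circ$, and let $\Ga$ be a subgroup of finite index in $G\cap\SL_N(\Z)$. We write $X=G/\Ga$, and $x_0$ for the identity coset. Algebraic groups are denoted by bold letters, and the identity components of their groups of real points by the corresponding italic letters. An orbit is \emph{periodic} if it is closed and carries a finite invariant measure. A closed subset of $X$ is \emph{homogeneous} if it is an orbit of a closed subgroup of $G$.

Our subject is the action on $X$ of a \emph{split subgroup} $B<G$, that is, a closed connected subgroup which is diagonalizable over $\R$. Margulis \cite[\S1.1]{Mar} conjectured that an orbit closure $\overline{Bx}$ is homogeneous unless the action has a rank one factor. In this generality the conjecture is false. Counterexamples are due to Maucourant \cite{Mau}, Shapira \cite{Sha} and Tomanov \cite{Tom}. Recently Wang and Wei \cite{WW} found bounded ones, for maximal split subgroups of $\operatorname{Sp}_{2m}(\R)$ and for split subgroups of $\SL_d(\R)$ of every dimension from $2$ to $d-2$.

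The classical positive result is the \emph{isolation theorem}. Let $A$ be the full group of positive diagonal matrices, acting on $\SL_d(\R)/\SL_d(\Z)$. Cassels and Swinnerton-Dyer \cite{CSD} showed for $d=3$ that a bounded $A$-orbit cannot accumulate on a compact orbit other than itself. Lindenstrauss and Weiss proved the following.

\begin{theorem}[\cite{LW}]\label{thm:LW}
For $d\ge3$, an $A$-orbit closure in $\SL_d(\R)/\SL_d(\Z)$ which contains a compact $A$-orbit is homogeneous. If $d$ is prime, it is that compact orbit or the whole space.
\end{theorem}

They also treated certain other lattices in $\SL_d(\R)$. Lindenstrauss and Shapira \cite{LS} extended the homogeneity statement to orbit closures containing a lattice from a number field which is not totally real, CM fields excepted. In all of these results the acting group is the whole of $A$.

This leaves the problem of whether isolation holds for smaller split groups and in other semisimple groups, where the bounded counterexamples above occur. The aim of this paper is to answer this question.

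\subsection{Isolation and density}
The \emph{hull} of a split subgroup is the smallest $\Q$-subgroup of $\bG$ containing it. A reductive $\Q$-group is \emph{anisotropic} if it contains no nontrivial $\Q$-split torus.

\begin{definition}
Let $B$ be a split subgroup, let $y=gx_0$, and let $\bR$ be the hull of $g^{-1}Bg$.
\begin{enumerate}
\item The point $y$ is \emph{toral} if $\bR$ is a torus with anisotropic centralizer.
\item There is a \emph{rank one factor at $y$} if, for some connected reductive $\Q$-subgroup $\bF$ containing $\bR$, the image of $g^{-1}Bg$ in $\bF/Z(\bF)$ has dimension one.
\end{enumerate}
\end{definition}

The orbit closure of a toral point is a compact torus (Lemma~\ref{lem:closure}). A point with a compact $B$-orbit is toral whenever $B$ is a maximal split subgroup or $X$ is compact. Our first theorem is the general form of isolation.

\begin{theorem}\label{thm:isolation}
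Let $B$ be a split subgroup and $y$ a toral point with no rank one factor. Let $Z\subset X$ be closed and $B$-invariant, and suppose that $y$ is a limit of points of $Z\smallsetminus Z_G(B)y$. Then $Z$ contains a periodic orbit of a noncompact connected semisimple subgroup of $G$.
\end{theorem}

Points of $Z_G(B)y$ have to be excluded, since they are toral themselves. Closed geodesics on a compact hyperbolic surface show that the hypothesis on rank one factors cannot be dropped.

For suitable tori we can determine the orbit closure. A maximal $\Q$-torus $\bT<\bG$ is \emph{irreducible} if it has no nontrivial proper $\Q$-subtorus. It is \emph{primitive} if no connected $\Q$-subgroup lies strictly between $\bT$ and $\bG$.

\begin{theorem}\label{thm:dense}
Let $\bT$ be an irreducible and primitive maximal $\Q$-torus, let $B$ be any split subgroup with $\dim B\ge2$, and let $x\in X$. Suppose that $\overline{Bx}$ contains a point $gx_0$ with $B\cap gTg^{-1}\ne\{e\}$. Then one of the following holds.
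\begin{enumerate}
\item $Bx$ is dense in $X$.
\item $x=g'x_0$ with $B<g'Tg'^{-1}$, and $\overline{Bx}$ is a compact orbit of a subgroup of $g'Tg'^{-1}$.
\end{enumerate}
\end{theorem}

Note that $B$ need share only one direction with $gTg^{-1}$, and that $\bT$ need not split over $\R$. In $\SL_d$ the theorem applies to the norm one torus of any number field of degree $d$, provided that $d$ is prime or the Galois group is doubly transitive (Lemma~\ref{lem:generic}). In particular, for $d$ prime the dichotomy of Theorem~\ref{thm:LW} extends to every subgroup of $A$ that is connected and of dimension at least two.

A maximal $\Q$-torus is \emph{generic} if the Galois group of its splitting field, acting on the characters, contains the Weyl group. This is the typical situation; see \cite{PR,GN}. Suppose that $\Ga$ is torsion free, and let $M=K\backslash X$ with $K<G$ maximal compact. Call a closed geodesic of $M$ generic if the corresponding element of $\Ga$ lies in a generic torus.

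\begin{corollary}\label{cor:flats}
Let $\bG$ be $\Q$-almost simple with a simply laced root system. Consider a flat of dimension at least two in $M$ whose unit tangent vectors accumulate at a vector tangent to a generic closed geodesic. Then the flat is dense in $M$, or it is parallel to a flat contained in a compact flat.
\end{corollary}

If there are two root lengths, the long roots give a $\Q$-subgroup between $\bT$ and $\bG$, so no torus is primitive. Theorem~\ref{thm:isolation} still applies, but the analogue of Theorem~\ref{thm:LW} can fail.

\begin{theorem}\label{thm:example}
Let $n\ge3$, let $\bG$ be the $\Q$-split group $\SO(n+1,n)$, let $\Ga=G\cap\SL_{2n+1}(\Z)$, and let $A$ be a maximal split subgroup. There is an $A$-orbit closure in $X$ which is not homogeneous, and which contains a compact $A$-orbit coming from an irreducible torus.
\end{theorem}

\subsection{Inhomogeneous approximation of algebraic vectors}
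Let $1,\alpha_1,\dots,\alpha_m$ be a basis of a real number field $\K$, with $m\ge2$. By \cite{Sha} for totally real cubic fields, and by \cite{LS} in general,
\begin{equation}\label{eq:C}
\liminf_{|q|\to\infty}|q|\prod_{i=1}^m\idist{q\alpha_i-\beta_i}=0\qquad\text{for all }\beta\in\R^m.
\end{equation}
This gives no control over the relative sizes of the factors. Working with a two dimensional group allows us to confine them to any prescribed ray.

\begin{theorem}\label{thm:dioph}
Suppose that $\K$ has no subfields other than $\Q$ and $\K$. Let $c_1,\dots,c_m$ be real numbers, not all zero, with $\sum c_i=0$. For every $\beta\in\R^m$ and $\eps>0$ there is $\tau\ge1$ such that the system
\begin{equation}\label{eq:system}
\idist{q\alpha_i-\beta_i}<\eps\,\tau^{c_i}q^{-1/m}\qquad(1\le i\le m)
\end{equation}
has infinitely many solutions in positive integers $q$.
\end{theorem}

For $1\le k<m$, take $c_i=m-k$ for $i\le k$ and $c_i=-k$ for $i>k$. We obtain the following strengthening of \eqref{eq:C} for these fields:
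$$\liminf_{q\to\infty}\ q\,\max_{i\le k}\idist{q\alpha_i-\beta_i}^{k}\,\max_{i>k}\idist{q\alpha_i-\beta_i}^{m-k}=0\qquad\text{for all }\beta\in\R^m.$$

Theorems~\ref{thm:isolation} and~\ref{thm:dense} and Corollary~\ref{cor:flats} are proved in \S\ref{sec:main}, using a proposition proved in \S\ref{sec:prop}. Theorem~\ref{thm:dioph} is proved in \S\ref{sec:dioph} and Theorem~\ref{thm:example} in \S\ref{sec:example}.

\section{Tori and their orbits}
We use the following standard facts. The natural map $X\to\SL_N(\R)/\SL_N(\Z)$ is proper. If $\bL$ is a connected reductive $\Q$-subgroup with anisotropic center, then $Lx_0$ is periodic, and it is compact when $\bL$ is anisotropic.

\subsection{Irreducible and primitive tori}
\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item If $\bG$ is $\Q$-almost simple and simply laced, then every generic torus is irreducible and primitive.
\item Let $\bT<\SL_d$ be the norm one torus of a number field $\K$ of degree $d$. If $\K$ has no subfields other than $\Q$ and $\K$, then $\bT$ is primitive. If $d$ is prime or the Galois group is doubly transitive, then $\bT$ is primitive and irreducible.
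\end{enumerate}
\end{lemma}
\begin{proof}
A connected $\Q$-subgroup containing $\bT$ is determined by a Galois invariant set of roots. The $\Q$-subtori of $\bT$ correspond to the Galois invariant subspaces of $X^*(\bT)\otimes\Q$.

(1) The Galois group permutes the irreducible components of the root system transitively, and the Weyl group is transitive on the roots of each component. So the roots form a single Galois orbit. The spans of the components are irreducible and pairwise nonisomorphic representations of the Weyl group, so there is no nonzero proper invariant subspace.

(2) Roots are ordered pairs of distinct embeddings of $\K$. The roots of an intermediate group define a Galois invariant preorder on the embeddings. A preorder on a finite set which is invariant under a transitive group is an equivalence relation, and so it corresponds to a subfield. Finally $X^*(\bT)\otimes\Q=\Q^d/\Q$, which is irreducible under a doubly transitive group, and under a $d$-cycle if $d$ is prime. In both of these cases $\K$ has no intermediate subfields.
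\end{proof}

\subsection{Two lemmas on orbits}
The closure of an orbit inside a compact torus orbit need not be algebraic. The first lemma says that it is as large as possible in the Zariski topology.

\begin{lemma}\label{lem:closure}
Let $B$ be a split subgroup whose hull $\bS$ is an anisotropic torus. Then $\overline{Bx_0}=Dx_0$ for a closed connected group $B<D<S$, and $D\cap\Ga$ is Zariski dense in $\bS$.
\end{lemma}
\begin{proof}
The closure of the image of $B$ in the compact group $S/(S\cap\Ga)\cong Sx_0$ is a connected subgroup. Let $D$ be the identity component of its preimage in $S$. Let $\bS'$ be the identity component of the Zariski closure of $D\cap\Ga$; it is a $\Q$-torus. As $D\cap\Ga$ is cocompact in $D$, the image of $D$ in $(\bS/\bS')(\R)$ is compact. Every character of $\bS$ is real and positive on $B$, so $B$ has trivial image in $\bS/\bS'$. Thus $B<\bS'$, and $\bS'=\bS$.
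\end{proof}

Let $B$ be a split subgroup with Lie algebra $\fb$, and let $\fg=\bigoplus_{\chi\in\fb^*}\fg_\chi$ be the weight decomposition of $\fg=\Lie G$. For a weight $\chi\neq0$ put $\fg_{[\chi]}=\bigoplus_{c>0}\fg_{c\chi}$. Then $U_\chi=\exp\fg_{[\chi]}$ is a unipotent group. It is normalized by $Z_G(B)$ and centralized by $B_\chi=\exp(\ker\chi)$, and no element of $U_\chi$ other than $e$ commutes with $B$. The next lemma is the usual first step of an isolation argument (cf.\ \cite{CSD,LW}).

\begin{lemma}\label{lem:exit}
Let $Z$ be closed and $B$-invariant. Let $y$ be a limit of points of $Z\smallsetminus Z_G(B)y$, with $\overline{By}$ compact. Then $uy'\in Z$ for some weight $\chi\ne0$, some $u\in U_\chi\smallsetminus\{e\}$ and some $y'\in\overline{By}$.
\end{lemma}
\begin{proof}
There are points $\exp(w_n)z_ny\in Z$ with $z_n\to e$ in $Z_G(B)$ and
$$0\ne w_n=\sum_{\psi\ne0}w_{n,\psi}\to0,\qquad w_{n,\psi}\in\fg_\psi.$$
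Identify $\fb^*$ with $\fb$ by an inner product. Let $r_n$ be the largest number such that $\|w_{n,\psi}\|\le e^{-r_n|\psi|}$ for all $\psi\neq0$. Then $r_n\to\infty$, and along a subsequence equality holds for a fixed weight $\chi$. Put $b_n=\exp(r_n\chi/|\chi|)$. The $\chi$-component of $\Ad(b_n)w_n$ has norm $1$, and the $\psi$-component has norm at most
$$\exp\Big(r_n\big((\psi,\chi)/|\chi|-|\psi|\big)\Big).$$
This is at most $1$, and it tends to $0$ unless $\psi$ is a positive multiple of $\chi$. So along a subsequence $\Ad(b_n)w_n\to w\in\fg_{[\chi]}\smallsetminus\{0\}$ and $b_ny\to y'$. The points $b_n\exp(w_n)z_ny=\exp(\Ad(b_n)w_n)z_nb_ny$ of $Z$ then converge to $\exp(w)y'$.
\end{proof}

\section{Proof of Theorems~\ref{thm:isolation} and~\ref{thm:dense} and Corollary~\ref{cor:flats}}\label{sec:main}
We first describe the strategy. For the full diagonal group of $\SL_d(\R)$ one applies the stabilizer of $y'$ to the point $uy'$ of Lemma~\ref{lem:exit}, and finds a unipotent ray in $Z$. A general $B$ may act freely on $\overline{By}$, so this is not available.

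We look instead at the $B_\chi$-orbit of $uy'$. Its closure is a compact torus orbit, which by Lemma~\ref{lem:closure} is too large to commute with $B$. Translating it by $B$ therefore stretches it, and unipotent invariance appears in the limit. This way of producing unipotent invariance is used in \cite{LS}. There the limit is identified by means of results special to the full diagonal group, among them Theorem~\ref{thm:LW}. We identify it by the following proposition, whose proof is postponed to \S\ref{sec:prop}. For $D=S$ it is essentially contained in the work of Eskin, Mozes and Shah \cite{EMS96,EMS97}, but we need it for groups $D$ which are not known to be algebraic.

\begin{proposition}\label{prop:translates}
Let $\bS$ be a $\Q$-torus with anisotropic centralizer, and let $D<S$ be a closed connected subgroup such that $D\cap\Ga$ is Zariski dense in $\bS$. Let $g_n\in G$ be such that $\Ad(g_n)Y$ is unbounded for some $Y\in\Lie D$. Then
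$$Z_\infty=\bigcap_k\overline{\bigcup_{n\ge k}g_nDx_0}$$
contains a periodic orbit of a noncompact connected semisimple subgroup of $G$. If $\bS$ is a primitive maximal torus, then $Z_\infty=X$.
\end{proposition}

We use the proposition in the following form.

\begin{lemma}\label{lem:main}
Let $Z$ be closed and $B$-invariant, and let $gx_0\in Z$. Suppose that $g^{-1}Bg$ has a closed connected subgroup $B_1$ with hull $\bS$ such that
\begin{enumerate}
\item $\bS$ is a torus with anisotropic centralizer,
\item $g^{-1}Bg$ does not centralize $\bS$.
\end{enumerate}
Then $Z$ contains a periodic orbit of a noncompact connected semisimple group. If $\bS$ is a primitive maximal torus, then $Z=X$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:closure}, $Z\supset g\overline{B_1x_0}=gDx_0$, where $D\cap\Ga$ is Zariski dense in $\bS$. By (2), some $b\in g^{-1}Bg$ does not centralize $D$, so $\Ad(b)Y\ne Y$ for some $Y\in\Lie D$. The map $\Ad(b)$ is diagonalizable with positive eigenvalues. Hence, after replacing $b$ by $b^{-1}$ if necessary, $\Ad(b^n)Y$ is unbounded. Since $gb^nDx_0\subset Z$, we may apply Proposition~\ref{prop:translates} with $g_n=gb^n$.
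\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolation}]
Conjugating $B$ and translating $Z$, we may assume that $y=x_0$. Let $\bR$ be the hull of $B$. Lemma~\ref{lem:exit} gives a point $urx_0\in Z$ with $r\in R$ and $u\in U_\chi\smallsetminus\{e\}$. As $r$ commutes with $B$, we may replace $Z$ by $r^{-1}Z$ and $u$ by $r^{-1}ur$. So we assume that $ux_0\in Z$.

We check the hypotheses of Lemma~\ref{lem:main} for $g=u$ and $B_1=B_\chi=u^{-1}B_\chi u$. The hull $\bS$ of $B_\chi$ is a subtorus of $\bR$. Its centralizer $\bF=Z_\bG(\bS)$ is a connected reductive $\Q$-group containing $\bR$. The image of $B$ in $\bF/Z(\bF)$ has dimension at most one, because $B_\chi$ is central in $\bF$. As there is no rank one factor, $B$ is central in $\bF$, and hence so is its hull $\bR$. Therefore $\bF=Z_\bG(\bR)$, which is anisotropic. This proves (1).

Suppose that $u^{-1}Bu<\bF$. Then for each $b\in B$ the element $b^{-1}u^{-1}bu\in U_\chi$ lies in $\bF$. It therefore commutes with $B$, and so is trivial. Thus $u$ commutes with $B$, contrary to $u\ne e$. This proves (2).
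\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $Z=\overline{Bx}$ and $B'=g^{-1}Bg$. The torus $\bT$ is irreducible of dimension at least two, so it is anisotropic, and it is its own centralizer. It is also the hull of every nontrivial split subgroup of $T$.

Suppose first that $B'\not\subset T$. The one parameter subgroup $B_1<B'$ through a nontrivial element $b\in B'\cap T$ lies in the Zariski closure of $\langle b\rangle$, hence in $T$. Its hull is $\bT$, and $B'$ does not centralize $\bT$. By Lemma~\ref{lem:main}, $Z=X$.

Suppose now that $B'\subset T$, so that $y=gx_0$ is toral. There is no rank one factor at $y$. Indeed, for any connected reductive $\Q$-group $\bF>\bT$ the group $Z(\bF)\cap\bT$ is finite or equal to $\bT$, so the image of $B'$ in $\bF/Z(\bF)$ has dimension $\dim B$ or $0$.

If $x=zy$ with $z\in Z_G(B)$, then alternative (2) holds with $g'=zg$, by Lemma~\ref{lem:closure}. Otherwise $Bx$ is disjoint from $Z_G(B)y$ and accumulates at $y$. The proof of Theorem~\ref{thm:isolation} then applies. In it $B_\chi$ is nontrivial, so $\bS=\bT$, and Lemma~\ref{lem:main} gives $Z=X$.
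\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flats}]
The flat is the image in $M$ of an orbit $Bx$, where $B$ is split and $\fb$ is orthogonal to $\Lie K$. Let the geodesic correspond to $\ga\in\Ga\cap\bT$, with $\bT$ generic. Since $K$ is compact, there are $gx_0\in\overline{Bx}$ and $\xi\in\fb\smallsetminus\{0\}$ such that
$$K\exp(t\xi)g\ga=K\exp((t+1)\xi)g\qquad\text{for all }t\in\R.$$
Then $g\ga g^{-1}=k\exp\xi$, with $k\in K$ commuting with $\exp(\R\xi)$. So $\exp\xi$ is the hyperbolic part of $g\ga g^{-1}$, and it lies in $gTg^{-1}$. By Lemma~\ref{lem:generic} we can apply Theorem~\ref{thm:dense}.

In case (1) the flat is dense. In case (2) it lifts to $Kg'B''$, where $B''=g'^{-1}Bg'<T$. Choose $g_0$ so that $g_0Tg_0^{-1}$ is stable under the Cartan involution. Then $Kg_0T$ is a flat with compact image in $M$, and $Kg'B''$ is parallel to its subflat $Kg_0B''$.
\end{proof}

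\section{Proof of Proposition~\ref{prop:translates}}\label{sec:prop}
\subsection{Preliminaries}
The proof follows the method of \cite{EMS96}. We begin by stating the results it uses. The first two concern nondivergence.

\begin{theorem}[{\cite[Theorem 1.1]{EMS97}}]\label{thm:EMS}
If $\bS$ is a $\Q$-torus with anisotropic centralizer, then there is a compact subset of $X$ which meets $gSx_0$ for every $g\in G$.
\end{theorem}

Fix $Y\in\fg$. In any given representation, the matrix coefficients of the curves $s\mapsto g\exp(sY)g'$, with $g,g'\in G$, lie in one finite dimensional space of exponential polynomials. On a short interval they are therefore uniformly $(C,\alpha)$-good \cite[Proposition 3.4]{KM}. Theorems~\ref{thm:KM} and~\ref{thm:lin} hold for every compact interval $I$ centered at $0$ which is short enough in terms of $Y$.

\begin{theorem}[{\cite[Theorem 5.2]{KM}}]\label{thm:KM}
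For all $\rho,\eps>0$ there is a compact set $X_0\subset X$ with the following property. If $g\in G$ satisfies $\sup_{s\in I}\|g\exp(sY)v\|\ge\rho$ for all $j$ and all nonzero $v\in\bigwedge^j\Z^N$, then
$$\big|\{s\in I:g\exp(sY)x_0\notin X_0\}\big|\le\eps|I|.$$
\end{theorem}

Now let $\bL$ be a connected reductive $\Q$-subgroup with anisotropic center, and put $\Ga_L=L\cap\Ga$. Let $\mathcal H$ be the set of closed connected subgroups $H<L$ such that $Hx_0$ is periodic and some one parameter unipotent subgroup of $H$ acts ergodically on it. For $H\in\mathcal H$ let $p_H\in\bigwedge^{\dim H}\fg$ be a nonzero vector representing $\Lie H$. The orbit $\Ga_Lp_H$ is closed and discrete \cite[Theorem 3.4]{DM}. Given a nontrivial one parameter unipotent subgroup $U<L$, put
$$N(H)=\{l\in L:l^{-1}Ul\subset H\},\qquad N^*(H)=N(H)\smallsetminus\bigcup_{H'\in\mathcal H,\ H'\subsetneq H}N(H').$$
We need Ratner's measure classification, and the linearization theorem of Dani and Margulis \cite{DM} in its version for exponential polynomial curves.

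\begin{theorem}[{\cite{Rat}; see \cite[Theorem 2.2]{MS}}]\label{thm:Ratner}
Let $\mu$ be a $U$-invariant probability measure on $Lx_0$. There are $H\in\mathcal H$, a compact set $C\subset N^*(H)$ with $\mu(Cx_0)>0$, and $l\in C$ with $lHx_0\subset\supp\mu$.
\end{theorem}

\begin{theorem}[{\cite[\S3]{EMS96}; see also \cite[\S4]{Shah}}]\label{thm:lin}
Let $H\in\mathcal H$, let $C\subset N^*(H)$ be compact, and let $\eps>0$. There are a bounded set $\Phi\subset\bigwedge^{\dim H}\fg$ and an open neighborhood $O$ of $Cx_0$ in $Lx_0$ such that for every $Y'\in\Lie L\cap\Ad(G)Y$ one of the following holds.
\begin{enumerate}
\item $|\{s\in I:\exp(sY')x_0\in O\}|\le\eps|I|$.
\item There is $\eta\in\Ga_L$ with $\exp(sY')\eta p_H\in\Phi$ for all $s\in I$.
\end{enumerate}
\end{theorem}

\subsection{Proof}
\emph{Step 1: a Zariski dense curve in $D$.}
Pass to a subsequence along which the norms of the linear maps $\Ad(g_n)|_{\Lie D}$ tend to infinity and the normalized maps converge. The torus $\bS$ has countably many proper subtori, and the Lie algebra of none of them contains $\Lie D$. Choose $Y\in\Lie D$ outside all of these Lie algebras and outside the kernel of the limit map. Then $\exp(\R Y)$ is Zariski dense in $\bS$, and $\|\Ad(g_n)Y\|\to\infty$. Fix $I$ as above.

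Let $V$ be a rational representation of $\bG$. A linear functional on $\operatorname{End}V$ which vanishes on the image of $\exp(IY)$ vanishes on that of $\exp(\R Y)$ by analyticity, and hence on that of $S$. So the image of each $t\in S$ is a linear combination of the images of finitely many fixed elements of $\exp(IY)$, with coefficients continuous in $t$. Thus for every compact $\Omega\subset S$ there is $c=c(\Omega,V)$ such that
\begin{equation}\label{eq:compare}
\sup_{t\in\Omega}\|gtv\|\le c\,\sup_{s\in I}\|g\exp(sY)v\|\qquad\text{for all }g\in G,\ v\in V.
\end{equation}

\emph{Step 2: nondivergence.}
Choose a compact $\Omega\subset S$ with $\Omega x_0=Sx_0$. By Theorem~\ref{thm:EMS}, the left side of \eqref{eq:compare} is bounded away from zero, uniformly in $g\in G$ and in nonzero $v\in\bigwedge^j\Z^N$. So Theorem~\ref{thm:KM} applies with the same $\rho$ to every $g$. Let $\lambda$ be the image of normalized Lebesgue measure on $I$ under $s\mapsto\exp(sY)x_0$. We have shown that the family $\{g_*\lambda:g\in G\}$ is tight.

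In particular, along a subsequence we can write $g_n\exp(s_nY)=h_n\ga_n$ with $s_n\in I$, $\ga_n\in\Ga$ and $h_n\to h\in G$. Then
$$g_nDx_0=h_n\ga_nDx_0,\qquad Y_n:=\Ad(\ga_n)Y=\Ad(h_n^{-1}g_n)Y\to\infty.$$
The measure $\mu_n=(\ga_n)_*\lambda$ is the image of normalized Lebesgue measure on $I$ under $s\mapsto\exp(sY_n)x_0$. Along a subsequence $\mu_n$ converges to a probability measure $\mu$, and
\begin{equation}\label{eq:support}
h\supp\mu\subset Z_\infty.
\end{equation}

\emph{Step 3: the ambient group.}
Put $\bS_n=\ga_n\bS\ga_n^{-1}$. Among the connected $\Q$-subgroups which contain $\bS_n$ for infinitely many $n$, let $\bL$ have least dimension, and keep only these $n$. By minimality, the tori $\bS_n$ in any further subsequence generate $\bL$.

No proper parabolic $\Q$-subgroup contains $\bS_n$. Otherwise $\bS_n$ would lie in a Levi $\Q$-subgroup, and would commute with a nontrivial $\Q$-split torus. By the theorem of Borel and Tits \cite{BT}, it follows that $\bL$ is reductive. Its center centralizes $\bS_n$, and so is anisotropic. Hence $Lx_0$ is periodic, and it carries the $\mu_n$ and $\mu$.

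\emph{Step 4: unipotent invariance.}
Along a subsequence $Y_n/\|Y_n\|\to W\in\Lie L$. All the $Y_n$ have the same eigenvalues, so $W$ is nilpotent. For fixed $r\in\R$, the element $\exp(rY_n/\|Y_n\|)$ shifts the parameter $s$ by $r/\|Y_n\|$. It therefore changes $\mu_n$ by $o(1)$ in total variation. In the limit, $\mu$ is invariant under $U=\exp(\R W)$.

Let $H$, $C$ and $l$ be given by Theorem~\ref{thm:Ratner}, and apply Theorem~\ref{thm:lin} with $\eps=\mu(Cx_0)/2$. For large $n$ we have $\mu_n(O)>\eps$. So there is $\eta_n\in\Ga_L$ with $\exp(IY_n)\eta_np_H\subset\Phi$. Taking $s=0$ and using discreteness, we may assume that $\eta_np_H=\eta p_H$ for a fixed $\eta\in\Ga_L$. Replace $H$ by $\eta H\eta^{-1}$, $p_H$ by $\eta p_H$, and $l$ by $l\eta^{-1}$. We then have
\begin{equation}\label{eq:bounded}
lHx_0\subset\supp\mu,\qquad \ga_n\exp(sY)\ga_n^{-1}p_H\in\Phi\quad\text{for all $n$ and all }s\in I.
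\end{equation}

\emph{Step 5: $H$ is normal in $L$.}
For $t\in S$ put $f_n(t)=\ga_nt\ga_n^{-1}p_H$. By \eqref{eq:compare} and \eqref{eq:bounded}, the sequence $f_n(t)$ is bounded for each $t$. Since $D\cap\Ga$ is Zariski dense in $\bS$, there are $\delta_1,\dots,\delta_k\in D\cap\Ga$ whose images in $\operatorname{End}(\bigwedge^{\dim H}\fg)$ span the same subspace as the image of $S$. The vectors $f_n(\delta_i)$ lie in the closed discrete set $\Ga_Lp_H$, so along a subsequence they do not depend on $n$. By linearity, $f_n=f$ does not depend on $n$.

Let $E$ be the span of $f(S)$; it contains $p_H$. For $t,t'\in S$ and every $n$,
$$(\ga_nt\ga_n^{-1})f(t')=f(tt').$$
So all the tori $\bS_n$ preserve $E$, and they have one and the same image in $\operatorname{GL}(E)$. As they generate $\bL$, the group $\bL$ acts on $E$ through a commutative quotient. Therefore $\bL'=[\bL,\bL]$ fixes $p_H$, and $L'$ normalizes $H$.

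Every unipotent subgroup of $L$ lies in $L'$, and the $L'$-orbits in $Lx_0$ are closed. Since $H\in\mathcal H$, this gives $Hx_0\subset L'x_0$, so $H<L'$. Thus $H$ is a connected normal subgroup of the semisimple group $L'$. It is therefore semisimple and normal in $L$, and it is noncompact because it contains a conjugate of $U$. By \eqref{eq:support} and \eqref{eq:bounded}, $Z_\infty$ contains $hlHx_0$, which is a periodic orbit of a conjugate of $H$. This proves the first assertion.

\emph{Step 6: the primitive case.}
Suppose that $\bS$ is a primitive maximal torus. Then so is $\bS_n$, and since $\bL$ is not a torus we have $\bL=\bG$. Moreover $\bG$ is $\Q$-almost simple, because the product of $\bS$ with a proper $\Q$-factor of $\bG$ would be an intermediate group. As $G$ is noncompact, $\Ga$ is Zariski dense in $\bG$ by Borel's density theorem.

The Zariski closure of $H\cap\Ga$ is an infinite $\Q$-subgroup normalized by $\Ga$, so it equals $\bG$. But $H$ is a product of almost simple factors of $G$, and such a product is Zariski dense only if it is all of $G$. Hence $H=G$ and $Z_\infty=X$. \qed

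\section{Application to Diophantine approximation}\label{sec:dioph}
In this section $d=m+1$, $G=\SL_d(\R)$ and $\Ga=\SL_d(\Z)$, and $e_0,\dots,e_m$ is the standard basis of $\R^d$. Let $\widehat X=(G\ltimes\R^d)/(\Ga\ltimes\Z^d)$ be the space of \emph{grids}, that is, translates of unimodular lattices. The projection $\widehat X\to X$ is proper. As in \cite{Sha}, we translate the problem into one about orbits of grids. To pass from $X$ to $\widehat X$ we use a theorem of Einsiedler and Lindenstrauss.

\begin{lemma}\label{lem:grids}
Let $B<G$ be a two dimensional split subgroup which fixes no nonzero vector of $\R^d$. Let $\widehat Z\subset\widehat X$ be a closed $B$-invariant set projecting onto $X$. Then every nonempty open subset of $\R^d$ meets some grid of $\widehat Z$.
\end{lemma}
\begin{proof}
Let $B_\Z\cong\Z^2$ be a lattice in $B$. Lift the Haar measure of $X$ to $\widehat Z$ by a Borel section, average over $B_\Z$, and pass to a limit. Since $B_\Z$ is ergodic on $X$, a typical ergodic component $\nu$ of the limit projects to Haar measure.

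By \cite[Theorem 1.6]{EL}, every $B_\Z$-invariant ergodic probability measure on $\widehat X$ which projects to Haar measure is algebraic. That is, it is the invariant measure on one orbit of a finite index subgroup of a real algebraic group. So the identity component $J$ of the stabilizer of $\nu$ projects onto $G$. As $G$ acts irreducibly on $\R^d$, the group $J$ is either $G\ltimes\R^d$ or the stabilizer of a point of $\R^d$. In the second case the point is fixed by $B_\Z$, which normalizes $J$, so it is $0$. In both cases $\supp\nu$ is $G$-invariant. The lemma follows, since $G$ is transitive on $\R^d\smallsetminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
Let $B=\{a_tb_r:t,r\in\R\}$, where
$$a_t=\diag(e^{-mt},e^t,\dots,e^t),\qquad b_r=\diag(1,e^{-c_1r},\dots,e^{-c_mr}).$$
Let $g_\alpha\in G$ be the map $(q,p_1,\dots,p_m)\mapsto(q,q\alpha_1+p_1,\dots,q\alpha_m+p_m)$.

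We first find the limit points of $a_tg_\alpha x_0$ as $t\to+\infty$, as in \cite{LS}. Let $\sigma_0=\mathrm{id},\sigma_1,\dots,\sigma_m$ be the embeddings of $\K$ in $\C$. The vectors
$$v_j=(1,-\sigma_j\alpha_1,\dots,-\sigma_j\alpha_m)\qquad(0\le j\le m)$$
form a basis of $\C^d$ which is permuted by the Galois group. The elements of $\SL_d$ that are diagonal in this basis form a copy $\bT$ of the norm one torus of $\K$. It is anisotropic, and it is primitive by Lemma~\ref{lem:generic}.

We have $g_\alpha v_0=e_0$, and $g_\alpha v_1,\dots,g_\alpha v_m$ span a hyperplane defined over $\R$. Let $u$ be the unipotent map which changes only the zeroth coordinate and takes this hyperplane to $\{w_0=0\}$. Put $g=ug_\alpha$. Then
\begin{equation}\label{eq:eigen}
gv_0=e_0,\qquad gv_j=(0,\alpha_1-\sigma_j\alpha_1,\dots,\alpha_m-\sigma_j\alpha_m)\quad(j\ge1).
\end{equation}
So $B_1=\{g^{-1}a_tg\}$ lies in $T$. Its hull is $\bT$, because the Galois conjugates of the cocharacter $(-m,1,\dots,1)$ span $\Lie\bT$. Write $\overline{B_1x_0}=Dx_0$ as in Lemma~\ref{lem:closure}. Since $a_tua_{-t}\to e$ as $t\to+\infty$, the set of limit points of $a_tg_\alpha x_0$ is $gDx_0$.

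We claim that $\Ad(b_ng)Y$, $n\ge1$, is unbounded for some $Y\in\Lie D$. If not, then $gDg^{-1}$ preserves the span $V$ of those $e_i$, $i\geq1$, for which $c_i$ is maximal. Its Zariski closure $g\bT g^{-1}$ then preserves $V\otimes\C$, which must contain one of the eigenvectors $gv_j$, necessarily with $j\ge1$. Choose $i$ with $c_i$ not maximal. By \eqref{eq:eigen} we get $\sigma_j\alpha_i=\alpha_i$. This is impossible because $\alpha_i$ generates $\K$, and the claim follows. Proposition~\ref{prop:translates} now gives
\begin{equation}\label{eq:onto}
\bigcap_k\overline{\bigcup_{r\ge k}b_rgDx_0}=X.
\end{equation}

Suppose that the theorem fails for some $\beta$ and $\eps$. Consider the grid $\xi=g_\alpha\Z^d-(0,\beta)$, and let $\Xi\subset\widehat X$ be the set of limit points of $a_t\xi$ as $t\to+\infty$. It is $a_t$-invariant and projects onto $gDx_0$. Put
$$O=\{w\in\R^d:0<w_0<1,\ |w_i|<\eps\text{ for }1\le i\le m\}.$$
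A point of $b_ra_t\xi$ has coordinates $w_0=e^{-mt}q$ and $w_i=e^{t-c_ir}(q\alpha_i+p_i-\beta_i)$. If it lies in $O$, then $q$ solves \eqref{eq:system} with $\tau=e^r$. So if a grid of $b_r\Xi$ with $r\ge0$ met $O$, we would obtain arbitrarily large solutions $q$ for this $\tau$, contrary to our assumption. Since $O$ is open, no grid of
$$\widehat Z=\bigcap_k\overline{\bigcup_{r\ge k}b_r\Xi}$$
meets $O$. But $\widehat Z$ is closed and $B$-invariant, and by \eqref{eq:onto} it projects onto $X$. This contradicts Lemma~\ref{lem:grids}.
\end{proof}

\section{Nonhomogeneous orbit closures in odd orthogonal groups}\label{sec:example}
In this section we prove Theorem~\ref{thm:example}. As in the examples of \cite{Mau,Sha,LS,Tom}, the orbit behaves differently in different regions of $A$. In ours it diverges on one side of a wall and fills out a periodic orbit on the other.

Let $\bG=\SO(Q)$, where $Q=w_0^2+\sum_{i=1}^nw_iw_{-i}$ in the basis $e_{-n},\dots,e_n$ of $\Z^{2n+1}$. Let $A$ be the group of positive diagonal matrices in $G$. Write $A=\{a_t\}\times A'$, where $A'$ fixes $e_{\pm1}$, and $a_t$ multiplies $e_{\pm1}$ by $e^{\pm t}$ and fixes the other basis vectors. Let $\bL\cong\SO(n,n)$ be the stabilizer of $e_0$, and let $\bF\cong\SO(n,n-1)$ be the stabilizer of $e_1-e_{-1}$ in $\bL$. Then $A<L$ and $A'<F$, and the orbits $Fx_0\subset Lx_0$ are periodic.

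Define a unipotent element $u\in G$ by
$$ue_0=e_0-2e_1,\qquad ue_{-1}=e_{-1}+e_0-e_1,\qquad ue_i=e_i\quad(i\ne0,-1).$$
It commutes with $A'$, and $a_tua_{-t}\to e$ as $t\to-\infty$. The integer vector $f=e_0+e_1-e_{-1}$ is fixed by $F$, and $uf=-e_{-1}$. By Moore's ergodicity theorem there is $z\in Fx_0$ with $\overline{A'z}=Fx_0$. We put $x=uz$.

\begin{lemma}\label{lem:example}
We have $\overline{Ax}=Lx_0\cup\bigcup_{t\in\R}a_tuFx_0$, and $x\notin Lx_0$.
\end{lemma}
\begin{proof}
Since $\overline{A'x}=uFx_0$, the set $\overline{Ax}$ is the closure of $\bigcup_ta_tuFx_0$. Every lattice in $a_tuFx_0$ contains the vector $a_tuf=-e^{-t}e_{-1}$. So these sets leave every compact subset of $X$ as $t\to+\infty$.

As $t\to-\infty$, the sets $a_tuFx_0=(a_tua_{-t})a_tFx_0$ have the same limit points as $a_tFx_0$. Now $F$ is the identity component of a symmetric subgroup of the simple group $L$, and $a_tF\to\infty$ in $L/F$. By \cite[Theorem 1.2]{EM}, the translates $a_tFx_0$ equidistribute in $Lx_0$. This proves the first assertion.

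If $x\in Lx_0$, then $uFx_0\subset Lx_0$. Every lattice in $Lx_0$ contains $e_0$, so $h^{-1}u^{-1}e_0=e_0+2h^{-1}e_1$ would be an integer vector for all $h\in F$. This is impossible, since $F$ is connected and does not fix $e_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
For $n\ge3$ the group $\bL$ is absolutely almost simple. By \cite[Theorem 1]{PR} it has an irreducible maximal $\Q$-torus $\bT$ which splits over $\R$. This torus is maximal in $\bG$ as well. Choose $l\in L$ with $lTl^{-1}=A$. Then $Alx_0=lTx_0$ is a compact orbit contained in $Lx_0\subset\overline{Ax}$.

If $\overline{Ax}$ were homogeneous, it would be a submanifold of $X$ of dimension at least $\dim L$. By Lemma~\ref{lem:example}, its open subset $\overline{Ax}\smallsetminus Lx_0$ is nonempty and lies in a smooth image of $\R\times F$. This is a contradiction, because $\dim L-\dim F=2n-1>1$.
\end{proof}

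\begin{thebibliography}{EMS97}

\bibitem[BT71]{BT}
A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs.~I}, Invent. Math. \textbf{12} (1971), 95--104.

\bibitem[CSD55]{CSD}
J.~W.~S. Cassels and H.~P.~F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{248} (1955), 73--96.

\bibitem[DM93]{DM}
S.~G. Dani and G.~A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16}, Part 1 (1993), 91--137.

\bibitem[EL19]{EL}
M.~Einsiedler and E.~Lindenstrauss, \emph{Joinings of higher rank torus actions on homogeneous spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 83--127.

\bibitem[EM93]{EM}
A.~Eskin and C.~McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993), 181--209.

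\bibitem[EMS96]{EMS96}
A.~Eskin, S.~Mozes, and N.~Shah, \emph{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. (2) \textbf{143} (1996), 253--299.

\bibitem[EMS97]{EMS97}
A.~Eskin, S.~Mozes, and N.~Shah, \emph{Non-divergence of translates of certain algebraic measures}, Geom. Funct. Anal. \textbf{7} (1997), 48--80.

\bibitem[GN11]{GN}
A.~Gorodnik and A.~Nevo, \emph{Splitting fields of elements in arithmetic groups}, Math. Res. Lett. \textbf{18} (2011), 1281--1288.

\bibitem[KM98]{KM}
D.~Y. Kleinbock and G.~A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) \textbf{148} (1998), 339--360.

\bibitem[LS12]{LS}
E.~Lindenstrauss and U.~Shapira, \emph{Homogeneous orbit closures and applications}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 785--807.

\bibitem[LW01]{LW}
E.~Lindenstrauss and B.~Weiss, \emph{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1481--1500.

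\bibitem[Mar00]{Mar}
G.~A. Margulis, \emph{Problems and conjectures in rigidity theory}, Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, pp.~161--174.

\bibitem[Mau10]{Mau}
F.~Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. (2) \textbf{171} (2010), 557--570.

\bibitem[MS95]{MS}
S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 149--159.

\bibitem[PR01]{PR}
G.~Prasad and A.~S. Rapinchuk, \emph{Irreducible tori in semisimple groups}, Int. Math. Res. Not. (2001), no.~23, 1229--1242.

\bibitem[Rat91]{Rat}
M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. (2) \textbf{134} (1991), 545--607.

\bibitem[Sh09]{Shah}
N.~A. Shah, \emph{Limiting distributions of curves under geodesic flow on hyperbolic manifolds}, Duke Math. J. \textbf{148} (2009), 251--279.

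\bibitem[Sha11]{Sha}
U.~Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. (2) \textbf{173} (2011), 543--557.

\bibitem[Tom13]{Tom}
G.~Tomanov, \emph{Locally divergent orbits on Hilbert modular spaces}, Int. Math. Res. Not. (2013), no.~6, 1404--1433.

\bibitem[WW26]{WW}
Z.~W. Wang and Y.~Wei, \emph{Inhomogeneous bounded orbits of diagonal groups}, preprint, arXiv:2612.46066.

\end{thebibliography}
\end{document}
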